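\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\title[The exact capacity of a non-additive quantum channel]
{Highly entangled subspaces from Weyl systems and the exact capacity of a non-additive quantum channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}{h_{\mathrm{sep}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}

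\begin{document}

\begin{abstract}
We compute the classical capacity of a family of finite dimensional quantum channels whose Holevo information is not additive. For each integer $L \ge 1$, we construct deterministically channels that have arbitrarily small Holevo information, transmit $L$ bits without error in two uses, and have classical capacity exactly $L/2$. We also compute the entanglement cost of an associated state, which is smaller than its entanglement of formation by almost $L/2$. The main new tool is a rapid decay inequality for Weyl operators with generic commutation phases.
\end{abstract}

\maketitle

\section{Introduction}

A quantum channel can be described by a subspace of a tensor product of two Hilbert spaces, one for the receiver and one for the environment. The channel is noisy when all unit vectors in this subspace are highly entangled, and the least entanglement entropy among them is its {\it minimum output entropy} $H_{\min}(\Phi)$. If the channel is used several times, the sender has access to a tensor power of the subspace, which may contain vectors that are less entangled than any product of vectors from the factors. For this reason the {\it classical capacity} is given by a limit \cite{Ho98, SW97},
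\begin{align}\label{HSW}
C(\Phi) = \lim_{m \to \infty} \frac1m \chi(\Phi^{\otimes m}),
\end{align}
where $\chi$ is the Holevo information. Definitions are recalled in Section \ref{prelim}.

For a long time it was expected that $C(\Phi) = \chi(\Phi)$ always holds. Hastings \cite{Ha09} disproved this by a random construction. The search for non-random examples motivated the work of Brannan and Collins \cite{BC18}, who obtained highly entangled subspaces from the {\it property of rapid decay} for free orthogonal quantum groups. Collins \cite{Co18} showed that rapid decay for free groups leads to a violation of additivity. Explicit violations are now known \cite{SG26}. The gain from entangled inputs can be arbitrarily large \cite{Wa26, CLW26a}, and it occurs already for channels on five qubits \cite{Fa26, CLW26b}.

These results bound $C(\Phi)$ from below, but do not determine it. The limit \eqref{HSW} has been evaluated for entanglement breaking channels \cite{Sh02}, depolarizing channels \cite{Ki03}, channels with a qubit output or input \cite{AF26, ZW26}, and a number of other classes. In all the cases that we know of, this was done by proving that entangled inputs are of no use, so that $C = \chi$. The following problem has therefore remained open since Hastings' work: {\it Find the classical capacity of a channel for which $C(\Phi) > \chi(\Phi)$.}

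In this paper we solve this problem. For every integer $L \ge 1$ and every $\delta > 0$, we construct a finite dimensional channel $\mc N$ such that
\begin{align}\label{summary}
\chi(\mc N) < \delta \qquad \text{and} \qquad \chi(\mc N^{\otimes 2m}) = mL \ \text{ bits} \quad (m \ge 1).
\end{align}
In particular $C(\mc N) = L/2$, with no error term (Theorem \ref{main}). The capacity is attained by a zero-error code of block length two, and the strong converse holds. With $L=2$, this gives a channel that is almost useless for product inputs and whose capacity is exactly one bit. The construction is deterministic and takes time polynomial in the dimension. It also yields a state whose entanglement cost can be computed exactly and differs from its entanglement of formation (Theorem \ref{cost}). There is an analogy with the Shannon capacity of the pentagon \cite{Lo79}, where a code of length two improves on all codes of length one and meets a multiplicative upper bound.

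Our upper bound starts from a recent theorem of Guo, Yao and Zhou \cite{GYZ26}, which controls the output purity of all tensor powers of a channel $\Phi$ by that of the conjugate pair $\Phi \otimes \overline \Phi$. Such a bound is sharp for the von Neumann entropy only if it is met by an output with flat spectrum. We therefore need a flat two-copy output, and a proof that no two-copy output has larger purity.

For the first point we use Weyl operators. They commute up to phases, so their products coincide in pairs, and this halves the rank of a two-copy output. Rank defects as a source of non-additivity go back to \cite{CHLMW08}. The closest precedents are \cite{ZZCW26}, where a rank defect is combined with a one-copy purity estimate, and \cite{CLW26b}, where Weyl operators give a flat two-copy output and a lower bound on the capacity.

The second point takes most of the work. It requires a rapid decay inequality for polynomials in Weyl operators. A spectral argument bounds the largest Schmidt coefficient in the relevant subspaces by roughly the square root of their relative dimension. This is the same order as for the subspaces of \cite{BC18}, and it just fails to be sufficient. We show that generic commutation phases give an estimate of strictly smaller order (Theorem \ref{RD}). A spectral gap argument then converts this asymptotic estimate into an optimal two-copy inequality (Theorem \ref{two-copy}).

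The paper is arranged as follows. Section \ref{prelim} contains background on channels, the theorem of \cite{GYZ26}, and the Weyl systems that we use. In Section \ref{decay}, the main section, we prove the rapid decay inequality and the two-copy inequality. In Section \ref{applications} we apply them to the classical capacity and to the entanglement cost.

\section{Preliminaries} \label{prelim}

All Hilbert spaces are complex and finite dimensional, inner products are linear in the second variable, and logarithms are in base $2$. We write $[n] = \{1, \ldots, n\}$. The normalized trace is denoted by $\tau$, the operator norm by $\|\cdot\|$, and the unnormalized Schatten norms by $\|\cdot\|_1$ and $\|\cdot\|_2$.

\subsection{Entangled subspaces and quantum channels}

Let $\Phi : \mc B(H) \to M_d$ be a quantum channel, and let $H(\rho) = -\Tr \rho \log \rho$. We set
\[
H_{\min}(\Phi) = \min_\rho H(\Phi(\rho)), \qquad
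\chi(\Phi) = \max_{(p_i, \rho_i)} \Big\{ H\Big(\sum_i p_i \Phi(\rho_i)\Big) - \sum_i p_i H(\Phi(\rho_i)) \Big\},
\]
where the maximum is over finite ensembles of input states. We will use the elementary bounds
\begin{align}\label{elementary}
\chi(\Phi) \le \log d - H_{\min}(\Phi), \qquad H(\rho) \ge -\log \Tr \rho^2 .
\end{align}
The number $\Tr \rho^2$ is the {\it purity} of $\rho$. It is a convex function of $\rho$.

A family of $d$ unitaries $(V_x)_{x \in D}$ on $H$ defines an isometry $\alpha_V: H \to \C^d \otimes H$ and, by tracing out $H$, a channel $\Phi_V$:
\begin{align}\label{channel}
\alpha_V(\xi) = \frac{1}{\sqrt d}\sum_{x} |x\rangle \otimes V_x \xi, \qquad
\Phi_V(\rho) = \frac1d \sum_{x,y} \Tr (V_x \rho V_y^*)\, |x\rangle\langle y| .
\end{align}
Thus $H_{\min}(\Phi_V)$ is the least entanglement entropy of a unit vector in $\alpha_V(H)$.

\subsection{Conjugate pairs}

For a positive operator $M$ on $H_A \otimes H_B$, let
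\[
\hs(M) = \max_{\|\xi\| = \|\eta\| = 1} \langle \xi \otimes \eta, M (\xi \otimes \eta) \rangle .
\]
In a tensor product of such operators, all the spaces $H_A$ are grouped together, and so are all the spaces $H_B$. A bar denotes entrywise complex conjugation. The following result is the only deep input to our upper bound.

\begin{theorem}[{\cite[Theorem 1]{GYZ26}}] \label{GYZ}
For any positive bipartite operators $M_1, \ldots, M_m$,
\[
\hs(M_1 \otimes \cdots \otimes M_m)^2 \le \prod_{j=1}^m \hs\big(M_j \otimes \overline{M_j}\big).
\]
\end{theorem}

As reported in \cite{GYZ26}, the underlying multiplicativity was found independently by Nilsson.

\subsection{Weyl systems and the commutation index}

Let $G$ be a finite abelian group, and let $\eps: G \times G \to \T$ be a bicharacter with $\eps(u,u) = 1$ for all $u$.

\begin{definition}
A {\it Weyl system} for $\eps$ is a family of unitaries $(W_u)_{u \in G}$ such that $W_0 = 1$,
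\[
W_uW_v \in \T W_{u+v}, \qquad W_uW_v = \eps(u,v) W_vW_u, \qquad \tau(W_u) = 0 \quad (u \ne 0).
\]
The {\it index} of a finite family $F = (u_j)_j$ of elements of $G$, possibly with repetitions, is
\[
\ind(F) = \sup_{\|z\|_2 \le 1} \Big\| \sum_j z_j W_{u_j} \Big\|^2 = \sup_{\|B\|_1 \le 1} \sum_j |\Tr (B W_{u_j})|^2 .
\]
\end{definition}

The two suprema agree by duality. The index is monotone, subadditive under unions, and invariant under translations of $F$. It is a variant of the commutation index of Pauli operators, and the next lemma is a version of the known bound by the Lov\'asz number \cite{HO22, KGKB25}.

\begin{lemma} \label{spectral}
For $Y \subseteq G$, let $E_Y$ be the Hermitian matrix $(\eps(u,v))_{u,v \in Y}$. Then $\ind(Y) \le \|E_Y\|$.
\end{lemma}

\begin{proof}
Let $Z = \sum_{u \in Y} z_u W_u$, let $\xi$ be a unit vector, and put $\xi_u = \overline{z_u}\, W_u^* \xi$. Since $W_u^*W_v = \eps(v,u) W_v W_u^*$, we have
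$\|Z\xi\|^2 = \sum_{u,v} \eps(v,u) \langle \xi_v, \xi_u \rangle \le \|E_Y\| \, \|z\|_2^2$.
\end{proof}

\begin{remark}
The subspace associated by \eqref{channel} to $(W_u)_{u \in Y}$ has relative dimension $1/|Y|$, and the largest eigenvalue of an output is $\ind(Y)/|Y|$. Since $\|E_Y\| \ge |Y|^{1/2}$, Lemma \ref{spectral} cannot bound this eigenvalue by less than the square root of the relative dimension.
\end{remark}

\subsection{The group and its words} \label{group}

Fix $L \ge 1$ once and for all. Let $k$ be a large integer, put $n = Lk$, and divide $[n]$ into $L$ {\it layers} $I_1, \ldots, I_L$ of size $k$. Asymptotic notation refers to $k \to \infty$, and the implied constants depend only on $L$. Put
\[
A = \Z_3 \times \Z_2 \times \Z_2, \qquad G = A^n, \qquad \gamma_0 = (1,1,0), \qquad \gamma_1 = (1,0,1).
\]
For $\gamma \in A$, we write $\gamma e_i$ for the element of $G$ with $\gamma$ in coordinate $i$ and zero elsewhere. We also write $u = (\dot u, \ddot u)$, where $\dot u \in \Z_3^n$ and $\ddot u \in \Z_2^{2n}$.

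A {\it letter} is a pair $s = (i,b) \in [n] \times \{0,1\}$, and we put $g_s = \gamma_b e_i$. The letters, ordered lexicographically, index the coordinates of $\Z_2^{2n}$, so that the vectors $\ddot g_s$ form its standard basis. A {\it word} is a sequence $x = (x_1, \ldots, x_L)$ of letters with $x_l \in I_l \times \{0,1\}$. Let $D$ be the set of words, and put
\[
d = |D| = (2k)^L, \qquad g(x) = \sum_{l=1}^L g_{x_l}, \qquad r(u) = \#\{(x,y) \in D^2 : g(x) - g(y) = u\}.
\]

For $l \in [L]$, define an involution $\theta_l$ of $D^2$ as follows. If $x_l \ne y_l$, it exchanges these two letters. If $x_l = y_l = (i,b)$, it replaces both by $(i,1-b)$. The $\theta_l$ generate a free action of $\Z_2^L$. For $s \ne s'$, the second component of $g_s + g_{s'}$ is non-zero and determines $\{s,s'\}$, whereas $2g_{(i,b)} = (2,0,0)e_i$ determines $i$ and does not depend on $b$. Hence
\begin{align}\label{orbits}
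g(x) + g(y) = g(x') + g(y') \iff (x,y) \text{ and } (x',y') \text{ lie in the same orbit}.
\end{align}
The group $A$ was chosen so that all these orbits have the same size $2^L$. In particular,
\begin{align}\label{energy}
\sum_u r(u)^2 = 2^L d^2 .
\end{align}

Finally, given {\it parameters} $a_{ij} \in \Z_3$ for $i<j$ in $[n]$, and $c_{ss'} \in \Z_2$ for letters $s < s'$, put
\[
\beta(u,v) = \omega^{\sum_{i<j} a_{ij} \dot u_i \dot v_j} \, (-1)^{\sum_{s<s'} c_{ss'} \ddot u_s \ddot v_{s'}}, \qquad \eps(u,v) = \frac{\beta(u,v)}{\beta(v,u)},
\]
where $\omega$ is a primitive cube root of unity. The formula
\begin{align}\label{regular}
W_u \delta_v = \beta(u,v) \delta_{u+v}
\end{align}
defines a Weyl system for $\eps$ on $\ell^2(G)$. It satisfies $W_uW_v = \beta(u,v)W_{u+v}$, and so $W_{g_s}^2 = W_{2g_s}$. The transposes $W_u^{\mathsf T}$ form a Weyl system for $\overline\eps$.

\section{Entanglement for generic Weyl systems and rapid decay inequalities} \label{decay}

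\subsection{Generic commutation phases}

Let $Y_j$ be the set of $u \in G$ that have at most $j$ non-zero coordinates, each with a non-zero $\Z_3$-component. We use three auxiliary integers,
\[
t = \Big\lfloor \frac{\log n}{(\log\log n)^{3/2}} \Big\rfloor, \qquad
\ell = \Big\lfloor \frac{\log n}{(\log\log n)^{3/4}} \Big\rfloor, \qquad
p = \big\lfloor n^{1/(48L)} \big\rfloor .
\]
The properties of $t$ and $\ell$ that matter are
\begin{align}\label{scales}
t + \frac{t \log n}{\ell} = O(\ell), \qquad \ell = o(t \log t), \qquad t \log t = o(\log n).
\end{align}

\begin{definition}
The bicharacter $\eps$ is {\it generic} if it satisfies the following conditions.
\begin{enumerate}
\item[(G1)] $\|E_{Y_j}\| \le 2^{j+2}\, 3^{\ell}\, |Y_j|^{\frac12 + \frac{1}{2\ell}}$ for $0 \le j \le 8Lt$.
\item[(G2)] If $u_1, \ldots, u_p, v_1, \ldots, v_p \in Y_{4L}$ and the $2p$ vectors $\dot u_i, \dot v_j$ are linearly independent over $\Z_3$, then the matrix $(\eps(u_i,v_j))_{i,j}$ has norm at most $p^{2/3}$.
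\item[(G3)] If $w \in G$ has at most $4L$ non-zero coordinates, $\gamma \in A$, and the orders of $w$ and $\gamma$ are not coprime, then $\big|\sum_{i \in I_l} \eps(\gamma e_i, w)\big| \le k^{2/3}$ for every $l$.
\end{enumerate}
\end{definition}

Clearly $\overline \eps$ is generic whenever $\eps$ is. Since $|Y_j| \le (9n)^j$, it follows from (G1), \eqref{scales} and Lemma \ref{spectral} that
\begin{align}\label{sqrt}
\ind(Y_j) \le e^{O(\ell)} |Y_j|^{1/2} \qquad (0 \le j \le 8Lt).
\end{align}

\begin{proposition} \label{existence}
If the parameters are uniformly distributed and $\lceil \sqrt n\, \rceil$-wise independent, then $\eps$ is generic with probability $1 - o(1)$.
\end{proposition}

\begin{proof}
Suppose first that the parameters are fully independent.

For (G1), put $Y = Y_j$ and expand
\[
\E \Tr E_Y^{2\ell} = \sum_{u_1, \ldots, u_{2\ell} \in Y} \E \, \big[ \eps(u_1,u_2)\eps(u_2,u_3) \cdots \eps(u_{2\ell},u_1) \big].
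\]
Let $U$ be the matrix over $\Z_3$ with columns $\dot u_1, \ldots, \dot u_{2\ell}$, and let $J$ be the cyclic shift on $\Z_3^{2\ell}$ minus its transpose. Averaging over $a$ shows that a term vanishes unless $UJU^{\mathsf T} = 0$. In that case the row space of $U$ is totally isotropic for $J$. As $\ker J$ has dimension $2$, the rank of $U$ is then at most $\ell+1$.

To count these terms, choose $\ell+1$ positions whose columns span the column space, and choose the elements of $Y$ in those positions. For each remaining element $u$, there are at most $3^{\ell+1}$ possibilities for $\dot u$, and then at most $4^j$ for $\ddot u$. Therefore
\[
\E \Tr E_Y^{2\ell} \le 4^\ell \, |Y|^{\ell+1} \big(3^{\ell+1} 4^j\big)^{\ell}.
\]
By Markov's inequality, (G1) fails with probability at most $(8Lt+1)4^{-\ell} = o(1)$.

For (G2), condition on $c$. Linear independence implies that the $p^2$ entries of the matrix are independent uniform cube roots of unity, multiplied by fixed signs. By Hoeffding's inequality and a net of the unit sphere of $\C^p$, the norm exceeds $p^{2/3}$ with probability $e^{-\Omega(p^{4/3})}$. There are only $e^{O(p \log n)}$ families to consider.

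For (G3), discard the at most $4L$ indices $i$ in the support of $w$. The other terms $\eps(\gamma e_i,w)$ are independent, and they have mean zero by the assumption on the orders. The absolute moment of order $30L$ of their sum is $O(k^{15L})$. So the required bound fails with probability $O(k^{-5L})$, and there are $O(k^{4L})$ choices of $(w,\gamma,l)$.

Each term in the two moment expansions, and each matrix in (G2), depends on fewer than $\sqrt n$ parameters when $k$ is large. The same estimates thus hold under the stated hypothesis.
\end{proof}

\subsection{Rapid decay beyond the square root}

For the rest of this section, $(W_u)$ is any Weyl system for a generic bicharacter. All estimates are uniform in this choice.

A {\it monomial family of degree $q$} is a family
\[
u(\mathbf i) = \sum_{j=1}^q \eta_j \, g_{(i_j,b_j)},
\]
indexed by the tuples $\mathbf i \in [n]^q$ with distinct entries, where the signs $\eta_j = \pm 1$ and the bits $b_j$ are fixed. Note that $u(\mathbf i) \in Y_q$, and that the support of $\dot u(\mathbf i)$ is the set of entries of $\mathbf i$. We first show that the commutation phases between two such families cancel against any two functions that are spread out.

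\begin{lemma} \label{cancel}
Let $u$ and $v$ be monomial families with degrees between $1$ and $4L$. For all functions $f,h$ on their index sets,
\[
\Big| \sum_{\mathbf i, \mathbf j} \eps(u(\mathbf i), v(\mathbf j)) f(\mathbf i) h(\mathbf j) \Big|
\le p^{-1/3} \|f\|_1\|h\|_1 + O(n^{1/16}) \big( \|f\|_2\|h\|_1 + \|f\|_1\|h\|_2 \big).
\]
\end{lemma}

\begin{proof}
We may assume that $\|f\|_1 = \|h\|_1 = 1$. Draw $\mathbf i_1, \ldots, \mathbf i_p$ with law $|f|$ and $\mathbf j_1, \ldots, \mathbf j_p$ with law $|h|$, all independently. The sum in the statement is the expectation of
\[
\frac{1}{p^2} \sum_{\mu,\nu=1}^p \eps(u(\mathbf i_\mu), v(\mathbf j_\nu)) \frac{f(\mathbf i_\mu)}{|f(\mathbf i_\mu)|} \frac{h(\mathbf j_\nu)}{|h(\mathbf j_\nu)|}.
\]
This has modulus at most $1$. By (G2), it has modulus at most $p^{-1/3}$ when the vectors $\dot u(\mathbf i_\mu), \dot v(\mathbf j_\nu)$ are linearly independent. If they are dependent, then some tuple has all its entries among the at most $8Lp$ entries drawn before it. Given the earlier draws, there are at most $(8Lp)^{4L}$ such tuples. By the Cauchy--Schwarz inequality and a union bound, dependence has probability at most $p(8Lp)^{2L}(\|f\|_2 + \|h\|_2)$. Finally, $p^{2L+1} \le n^{1/16}$.
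\end{proof}

We can now prove the rapid decay inequality. Two ideas in the proof come from elsewhere. That random commutation phases suppress crossing pairings is the mechanism of Speicher's central limit theorem \cite{Sp92}. That a spectral bound improves on passing to a high power, because monomials are indexed by unordered sets, is the principle of the Kikuchi hierarchy \cite{WEM19}.

\begin{theorem} \label{RD}
Every monomial family of degree $q$, with $1 \le q \le 4L$, has index $o(n^{q/2})$.
\end{theorem}

\begin{proof}
We must show that $\|Z\|^2 = o(n^{q/2})$ for all operators
\[
Z = \sum_{\mathbf i} z(\mathbf i) \, W_{g_{(i_1,b_1)}}^{\eta_1} \cdots W_{g_{(i_q,b_q)}}^{\eta_q}, \qquad \|z\|_2 \le 1,
\]
where $z$ vanishes on tuples with a repeated entry.

\smallskip
{\it Step 1: Removing heavy indices.} Call $i \in [n]$ heavy if $\sum_{\mathbf i : i_j = i} |z(\mathbf i)|^2 > n^{-1/4}$ for some $j$. There are at most $qn^{1/4}$ heavy indices. The elements $u(\mathbf i)$ for which $\mathbf i$ has a heavy entry are covered, with multiplicities, by $O(n^{1/4})$ translates of $Y_{q-1}$. By \eqref{sqrt}, the corresponding part of $Z$ has squared norm at most $n^{q/2 - 1/4 + o(1)}$. After deleting it, we may assume that
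\begin{align}\label{spread}
\sum_{\mathbf i : \, i_j = i} |z(\mathbf i)|^2 \le n^{-1/4} \qquad (i \in [n], \ j \in [q]).
\end{align}

\smallskip
{\it Step 2: Reduction of the moments to pairings.} Put $P = 4qt$. In this step and the next we prove that
\begin{align}\label{moment}
\tau\big((Z^*Z)^{2t}\big) \le (4q)^P + o(1).
\end{align}
We use the following form of the Cauchy--Schwarz inequality. Suppose that the functions $f_B \ge 0$ depend on subsets of a finite set of variables, and that each variable occurs in at least two of them. Then, summing over the variables one at a time, we get
\begin{align}\label{CS}
\sum \prod_B f_B \le \prod_B \|f_B\|_2 .
\end{align}

Divide $[P]$ into $4t$ consecutive {\it blocks} of size $q$, one for each factor $Z$ or $Z^*$. Expanding the moment gives a sum over labellings $\phi : [P] \to [n]$,
\[
\tau\big((Z^*Z)^{2t}\big) = \sum_{\phi} \Big( \prod_B z_B(\phi|_B) \Big) \, \tau\Big( \prod_{\nu=1}^P W_{g_{(\phi(\nu), b'_\nu)}}^{\eta'_\nu} \Big).
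\]
Here $z_B$ is either $z$, or $\overline z$ with its variables reversed, and the signs $\eta'_\nu$ and bits $b'_\nu$ do not depend on $\phi$. Put $u_\nu = \eta'_\nu \, g_{(\phi(\nu),b'_\nu)}$. A term vanishes unless $\sum_\nu u_\nu = 0$, which forces every value of $\phi$ to occur at least twice. It also vanishes unless $\phi$ is injective on each block.

Consider such labellings in which some value $i$ occurs at least three times. Fix the partition of $[P]$ into level sets, and apply \eqref{CS} to all the variables except $i$. We are left with at most $\sum_i (m_1(i) m_2(i) m_3(i))^{1/2}$, where $m_1,m_2,m_3$ are one-variable marginals of $|z|^2$. By \eqref{spread}, this is at most $n^{-1/8}$. The sum of $\prod_B |z_B|$ over all these labellings is therefore at most $P^P n^{-1/8}$.

For the other labellings, the level sets form a pairing $\pi$ of $[P]$, whose pairs we call {\it chords}. Only those pairings contribute in which every chord joins two different blocks and has equal bits and opposite signs at its ends. For such a pairing, the two unitaries on a chord are inverse to each other. Cancelling them, we find that the trace equals
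\[
\prod \eps(u_\mu,u_\nu),
\]
the product being over all crossings $\mu < \nu < \mu' < \nu'$ of chords $\{\mu,\mu'\}$ and $\{\nu,\nu'\}$. Let $S(\pi)$ be the sum of this product times $\prod_B z_B$ over all labellings of the chords, now allowing different chords to have equal labels. The added terms are covered by the preceding paragraph. Since $P^P = n^{o(1)}$ by \eqref{scales}, we obtain
\begin{align}\label{pairings}
\tau\big((Z^*Z)^{2t}\big) = \sum_\pi S(\pi) + o(1).
\end{align}
Moreover $|S(\pi)| \le 1$, by \eqref{CS}.

\smallskip
{\it Step 3: Crossings.} Call a crossing {\it far} if its four endpoints lie in four different blocks $B_1 < B_2 < B_3 < B_4$. Suppose that $\pi$ has a far crossing. Let $\mathbf i$ list the labels of all the chords from $B_1$ to $B_3$, and let $\mathbf j$ list those of all the chords from $B_2$ to $B_4$. Each chord of the first kind crosses each chord of the second kind. The product of the corresponding phases is $\eps(u(\mathbf i), v(\mathbf j))$, for two monomial families $u,v$ of degree at most $q$. No other factor depends on both $\mathbf i$ and $\mathbf j$. When the remaining labels are fixed, we may thus apply Lemma \ref{cancel} to the sum over $\mathbf i$ and $\mathbf j$, with
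\[
|f| = |z_{B_1} z_{B_3}|, \qquad |h| = |z_{B_2} z_{B_4}| .
\]

Multiply the resulting bound by the other factors $|z_B|$ and sum over the remaining labels. By \eqref{CS}, the term $\|f\|_1\|h\|_1$ contributes at most $1$. For the term $\|f\|_2\|h\|_1$, regard $F = \|f\|_2$ as a single function of the remaining labels in $B_1$ and $B_3$. No remaining chord joins these two blocks, so
\[
\|F\|_2^2 = \sum_{\mathbf i} m_{B_1}(\mathbf i) \, m_{B_3}(\mathbf i) \le n^{-1/4},
\]
where $m_B$ is the marginal of $|z_B|^2$ on $\mathbf i$, and we used \eqref{spread}. Applying \eqref{CS} to $F$ and the $|z_B|$ with $B \ne B_1,B_3$, we see that this term contributes at most $n^{-1/8}$. The last term is symmetric. Hence
\[
|S(\pi)| \le p^{-1/3} + O(n^{-1/16}).
\]
There are $n^{o(1)}$ pairings, so those with a far crossing contribute $o(1)$ to \eqref{pairings}.

If $\pi$ has no far crossing, then each chord crosses only chords that share a block with it, and there are at most $2q-2$ of those. The chords can thus be coloured with $2q$ colours so that chords of the same colour do not cross. The pairing is determined once we know, for each point of $[P]$, the colour of its chord and whether it is a left or a right endpoint. There are consequently at most $(4q)^P$ such pairings, and \eqref{moment} follows.

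\smallskip
{\it Step 4: From moments to the norm.} Put $N = 2qt$, and let $\Sigma \subseteq G$ be the set of sums of $N$ elements of the form $\pm g_s$. Then $(Z^*Z)^t$ lies in the span of $(W_u)_{u \in \Sigma}$. These operators are orthonormal for $\tau$, so
\begin{align}\label{power}
\|Z\|^{4t} = \big\|(Z^*Z)^t\big\|^2 \le \ind(\Sigma) \, \tau\big((Z^*Z)^{2t}\big).
\end{align}

Let $K_j$ be the set of $u \in G$ with $\dot u = 0$ and at most $j$ non-zero coordinates. In an element of $\Sigma$, a non-zero coordinate whose $\Z_3$-component vanishes uses at least two summands. Hence $\Sigma \subseteq \bigcup_{j \le N/2} (K_j + Y_{N-2j})$. As $N \le n$, we have
\[
\sum_{i \le j} \binom ni \le \Big(\frac nN\Big)^j \Big(1 + \frac Nn\Big)^n \le \Big(\frac nN\Big)^j e^N .
\]
Therefore $|K_j| \le (3n/N)^j e^N$ and $|Y_j| \le (8n/N)^j e^N$. Using \eqref{sqrt} and $N = O(\ell)$, we get
\[
\ind(\Sigma) \le \sum_{j \le N/2} |K_j| \ind(Y_{N-2j}) \le e^{O(\ell)} \Big(\frac nN\Big)^{N/2}.
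\]
Together with \eqref{moment} and \eqref{power}, this gives $\|Z\|^2 \le e^{O(\ell/t)} (n/t)^{q/2}$. Since $\ell/t = o(\log t)$, the theorem follows.
\end{proof}

We shall use Theorem \ref{RD} through the quantity
\[
\kappa = \sup_{\|B\|_1 \le 1} \ \sum_{w \ne 0} (r*r)(w) \, |\Tr (BW_w)|^2 ,
\]
where $*$ denotes convolution on $G$.

\begin{corollary} \label{kappa}
We have $\kappa = o(d^2)$.
\end{corollary}

\begin{proof}
The number $\kappa$ is the index of the family $g(x) - g(y) + g(x') - g(y')$, taken over the quadruples of words for which this element is non-zero. A quadruple consists of $4L$ letters $(i_\nu,b_\nu)$. Classify the quadruples by their bits and by the partition of $[4L]$ into level sets of $\nu \mapsto i_\nu$. There are $O(1)$ classes, and $d^2 = (2n/L)^{2L}$, so it suffices to show that each class has index $o(n^{2L})$. Suppose that the partition has $q$ singletons and $j$ larger parts. Then $q + 2j \le 4L$.

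If $q \ge 1$, fix the indices of the larger parts. What remains is contained in a translate of a monomial family of degree $q$. By Theorem \ref{RD}, the class has index $o(n^{j + q/2}) = o(n^{2L})$.

If $q = 0$, then some part contributes $\gamma e_i$ to the sum, where $\gamma \ne 0$ depends only on the class. Fixing the other $j-1$ indices leaves a subset of a translate of $Y = \{\gamma e_i : i \in [n]\}$. By (G3), applied to $w = \gamma e_i - \gamma e_{i'}$, the off-diagonal entries of $E_Y^2$ have modulus at most $Lk^{2/3}$. Hence $\|E_Y\|^2 \le n + nLk^{2/3}$. By Lemma \ref{spectral}, the class has index $o(n^j) = o(n^{2L})$.
\end{proof}

\subsection{An optimal two-copy inequality}

From now on $k$ is so large that $k \ge 3$ and $\kappa \le d^2/64$. The next inequality has no error term, and equality holds when $T$ is a multiple of the identity.

\begin{theorem} \label{two-copy}
For every operator $T$ with $\|T\|_2 = 1$,
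\[
\sum_{u,v} r(u) r(v) \, |\Tr (T^* W_u T W_v^*)|^2 \le \sum_u r(u)^2 = 2^L d^2 .
\]
\end{theorem}

\begin{proof}
For $X \ge 0$ with $\|X\|_2 = 1$, let $\Gamma(X)$ be the Gram matrix of the operators $\sqrt{r(u)}\, X^{1/2} W_u X^{1/2}$ for the Hilbert--Schmidt inner product:
\[
\Gamma(X)_{uv} = \sqrt{r(u)r(v)} \, \Tr (X W_u^* X W_v).
\]
By the polar decomposition, $T = X_1^{1/2} U X_2^{1/2}$, where $X_1 = (TT^*)^{1/2}$, $X_2 = (T^*T)^{1/2}$ and $U$ is unitary. Put
\[
\xi_u = \sqrt{r(u)}\, X_1^{1/2} W_u X_1^{1/2}, \qquad \zeta_v = \sqrt{r(v)}\, U X_2^{1/2} W_v X_2^{1/2} U^* .
\]
The left side of the theorem is
\[
\sum_{u,v} |\langle \zeta_v, \xi_u \rangle|^2 = \Tr \Big( \sum_u |\xi_u\rangle\langle \xi_u| \sum_v |\zeta_v\rangle\langle \zeta_v| \Big) \le \|\Gamma(X_1)\|_2 \, \|\Gamma(X_2)\|_2 .
\]
Let $R$ be the diagonal matrix with entries $r(u)$. It suffices to prove that $\Gamma = \Gamma(X)$ satisfies $\|\Gamma\|_2 \le \|R\|_2$ for every $X$. Put
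\[
\rho = X^2, \qquad X_u = W_u^* X W_u, \qquad \delta = \frac{1}{d^2} \sum_u r(u) \|X - X_u\|_2^2 .
\]
We will show that the diagonal of $\Gamma$ falls short of $R$ by an amount proportional to $\delta$, and that the off-diagonal entries cannot make up for this.

Since $r(u) - \Gamma_{uu} = \frac12 r(u) \|X - X_u\|_2^2$ and $r(u)^2 \ge r(u)$, we have
\begin{align}\label{loss}
\Tr \big((R - \Gamma) R\big) \ge \tfrac12 d^2 \delta .
\end{align}
Next, every operator $Z$ satisfies
\[
\Tr (X Z^* X Z) = \langle ZX, XZ \rangle \le \tfrac12 \Tr \big( \rho (Z^*Z + ZZ^*) \big).
\]
Taking $Z = \sum_u z_u \sqrt{r(u)} W_u$, we obtain $0 \le \Gamma \le R + \Delta$, where $\Delta$ is a Hermitian matrix with zero diagonal and $|\Delta_{uv}| \le \sqrt{r(u)r(v)} \, |\Tr (\rho W_{v-u})|$. Thus
\begin{align}\label{offdiag}
\|\Delta\|_2^2 \le \sum_{w \ne 0} (r*r)(w) \, |\Tr (\rho W_w)|^2 .
\end{align}

To estimate this sum, let $\rho' = d^{-2} \sum_u r(u) X_u^2$. We have $\|X^2 - X_u^2\|_1 \le 2\|X - X_u\|_2$ and $\sum_u r(u) = d^2$, so $\|\rho - \rho'\|_1 \le 2\sqrt\delta$. On the other hand,
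\[
\Tr (\rho' W_w) = \Big| \frac1d \sum_{x \in D} \eps(g(x),w) \Big|^2 \Tr (\rho W_w).
\]
The average over $x$ factors over the layers, and $\gamma_0,\gamma_1$ have order $6$. By (G3), the factor in front of the trace is therefore at most $k^{-2/3} \le \frac12$ for every non-zero $w$ in the support of $r*r$. For such $w$ it follows that $|\Tr (\rho W_w)| \le 2 |\Tr ((\rho - \rho') W_w)|$. By \eqref{offdiag} and the definition of $\kappa$,
\begin{align}\label{gain}
\|\Delta\|_2^2 \le 4\kappa \|\rho - \rho'\|_1^2 \le 16 \kappa \delta \le \tfrac14 d^2 \delta .
\end{align}

Finally, since $0 \le \Gamma \le R + \Delta$ and $\Tr (R\Delta) = 0$,
\[
\|\Gamma\|_2^2 \le \Tr (\Gamma R) + \Tr \big((\Gamma - R)\Delta\big) \le \Tr (\Gamma R) + \tfrac14 \|\Gamma - R\|_2^2 + \|\Delta\|_2^2 .
\]
Expanding the square and rearranging gives
\[
\tfrac34 \big( \|\Gamma\|_2^2 - \|R\|_2^2 \big) \le \|\Delta\|_2^2 - \tfrac12 \Tr \big((R - \Gamma) R\big).
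\]
The right side is at most $0$, by \eqref{loss} and \eqref{gain}.
\end{proof}

Let us call $\Phi_V$ a {\it generic word channel} if $V_x \in \T W_{g(x)}$ for all $x \in D$, where $(W_u)$ is a Weyl system for a generic bicharacter.

\begin{corollary} \label{purity}
Every output of a generic word channel has purity at most $(1 + \kappa/d^2)/d$. Every output of a tensor product of $m$ generic word channels has purity at most $(2^{L/2}/d)^m$.
\end{corollary}

\begin{proof}
The purity of $\Phi_V(\rho)$ is $d^{-2} \sum_u r(u) |\Tr (\rho W_u)|^2$. Since $r(0) = d$, we have $r*r \ge d\, r$, and the first claim follows.

For the second claim, associate to $\Phi_V$ the positive operator
\[
M = \Big| \frac1d \sum_{x \in D} V_x \otimes \overline{V_x} \Big|^2 = \frac{1}{d^2} \sum_u r(u) \, W_u \otimes \overline{W_u} .
\]
For unit vectors $\xi,\eta$ on two copies of the input space, the expectation of $M \otimes \overline M$ in $\xi \otimes \overline\eta$ is
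\[
\frac{1}{d^4} \sum_{u,v} r(u) r(v) \, \langle \xi, (W_u \otimes \overline{W_v}) \xi \rangle \, \overline{\langle \eta, (W_u \otimes \overline{W_v}) \eta \rangle}.
\]
If $T$ is the coefficient matrix of $\xi$, the first inner product equals $\Tr (T^* W_u T W_v^*)$, and similarly for $\eta$. The Cauchy--Schwarz inequality and Theorem \ref{two-copy} give $\hs(M \otimes \overline M) \le 2^L/d^2$.

Now let $M_1, \ldots, M_m$ correspond to the $m$ channels. By convexity it suffices to consider a pure input $\xi$. Its output has purity $\langle \xi \otimes \overline\xi, (M_1 \otimes \cdots \otimes M_m)(\xi \otimes \overline\xi) \rangle$, and Theorem \ref{GYZ} completes the proof.
\end{proof}

\section{Applications} \label{applications}

\subsection{The classical capacity}

Given parameters $(a,c)$ and $\sigma \in \{0,1\}^L$, define $c^\sigma$ by adding $\sigma_l$ to $c_{ss'}$ whenever the letters $s < s'$ both belong to layer $l$. Let $\eps^\sigma$ and $W^\sigma$ be the bicharacter and the Weyl system \eqref{regular} with parameters $(a,c^\sigma)$. The shift $c \mapsto c^\sigma$ preserves the hypothesis of Proposition \ref{existence}. For large $k$, we can therefore fix $(a,c)$ so that all the $2^L$ bicharacters $\eps^\sigma$ are generic. For a letter $s = (i,b)$ in layer $l$ and a word $x$, put
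\[
V^\sigma_s = (\sqrt{-1})^{\,b\sigma_l} \, W^\sigma_{g_s}, \qquad V^\sigma_x = V^\sigma_{x_1} \cdots V^\sigma_{x_L}, \qquad
V_x = \bigoplus_{\sigma \in \{0,1\}^L} \Big( V_x^\sigma \oplus (V_x^\sigma)^{\mathsf T} \Big).
\]
The unitaries $V_x$ act on $H = \bigoplus_\sigma (H_\sigma \oplus H'_\sigma)$, where each summand is a copy of $\ell^2(G)$. Our channel is
\[
\mc N = \Phi_V : \mc B(H) \to M_d, \qquad \dim H = 2^{L+1} 12^{Lk}, \qquad d = (2k)^L .
\]
It measures which summand the input lies in, and then applies a generic word channel.

\begin{theorem} \label{main}
Fix $L \ge 1$. For all sufficiently large $k$, the channel $\mc N$ has the following properties.
\begin{enumerate}
\item $H_{\min}(\mc N) = \log d - o(1)$ and $\chi(\mc N) = o(1)$.
\item Two uses of $\mc N$ transmit $L$ bits with zero error.
\item For every $m \ge 1$,
\[
H_{\min}(\mc N^{\otimes m}) \ge m\Big(\log d - \frac L2\Big), \qquad \chi(\mc N^{\otimes m}) \le \frac{mL}{2},
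\]
and both are equalities when $m$ is even. In particular, $C(\mc N) = L/2$.
\item A code for $\mc N^{\otimes m}$ with $K$ equally likely messages is decoded correctly with probability at most $(2^{mL/2}/K)^{1/2}$.
\end{enumerate}
Moreover, such a channel can be constructed deterministically in time polynomial in $\dim H$.
\end{theorem}

\begin{proof}
An output of $\mc N^{\otimes m}$ is a convex combination of outputs of tensor products of generic word channels. Hence both bounds of Corollary \ref{purity} apply to $\mc N$. Together with \eqref{elementary} and Corollary \ref{kappa}, this proves (1) and the two inequalities in (3).

To prove (2), we encode $\sigma \in \{0,1\}^L$ by the maximally entangled vector
\[
\Omega_\sigma = |G|^{-1/2} \sum_{v \in G} \delta_v \otimes \delta_v \in H_\sigma \otimes H'_\sigma .
\]
Then $(V_x \otimes V_y)\Omega_\sigma = (V^\sigma_x V^\sigma_y \otimes 1)\Omega_\sigma$. Write $V^\sigma_x V^\sigma_y = \varphi_\sigma(x,y) W^\sigma_{g(x)+g(y)}$, with $\varphi_\sigma(x,y) \in \T$. By \eqref{orbits} and the orthonormality of the $W_u^\sigma$, the output is
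\begin{align}\label{flat}
\rho_\sigma = \frac{2^L}{d^2} \sum_{O} |\varphi_{\sigma,O}\rangle\langle \varphi_{\sigma,O}|, \qquad
\varphi_{\sigma,O} = 2^{-L/2} \sum_{(x,y) \in O} \varphi_\sigma(x,y) \, |x\rangle \otimes |y\rangle,
\end{align}
where $O$ runs over the $d^2/2^L$ orbits in $D^2$.

We claim that the ratio $\varphi_\sigma(\theta_l(x,y))/\varphi_\sigma(x,y)$ is $(-1)^{\sigma_l}$ times a phase that does not depend on $\sigma$. Commutation phases between different layers do not depend on $\sigma$, so it is enough to examine the product $V^\sigma_{x_l}V^\sigma_{y_l}$. For distinct letters $s,s'$ in layer $l$, and for $i \in I_l$, we have
\[
V^\sigma_s V^\sigma_{s'} = (-1)^{\sigma_l} \eps^0(g_s,g_{s'}) \, V^\sigma_{s'} V^\sigma_s, \qquad
\big(V^\sigma_{(i,1)}\big)^2 = (-1)^{\sigma_l} \big(V^\sigma_{(i,0)}\big)^2 .
\]
This proves the claim. If we identify an orbit $O$ with $\Z_2^L$, then $\varphi_\sigma/\varphi_0$ is a constant multiple of the character given by $\sigma$. The vectors $\varphi_{\sigma,O}$ are therefore orthonormal as $\sigma$ and $O$ vary. So the $2^L$ states $\rho_\sigma$ have orthogonal supports, which proves (2).

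By \eqref{flat}, each $\rho_\sigma$ has entropy $2\log d - L$, and their uniform mixture is maximally mixed. Tensor products of the inputs $\Omega_\sigma$ thus give equality in (3) for even $m$. The value of $C(\mc N)$ follows from \eqref{HSW}.

For (4), let $\rho_1, \ldots, \rho_K$ be the outputs of the code and let $(Q_j)$ be the decoding measurement. Since $\sum_j \|Q_j\|_2^2 \le \sum_j \Tr Q_j = d^m$, Corollary \ref{purity} gives
\[
\frac1K \sum_j \Tr (\rho_j Q_j) \le \frac1K \Big(\sum_j \|\rho_j\|_2^2\Big)^{1/2} d^{m/2} \le \Big(\frac{2^{mL/2}}{K}\Big)^{1/2}.
\]

It remains to find the parameters. There are $O(n^2)$ of them. The standard construction by polynomials over finite fields of characteristic $3$ and $2$ gives a $\lceil\sqrt n\,\rceil$-wise independent uniform sample space of size $n^{O(\sqrt n)}$. By Proposition \ref{existence}, it contains a point for which every $\eps^\sigma$ is generic. Conditions (G1)--(G3) can be checked by enumeration and exact arithmetic in time $n^{O(t+p)}$. The whole search takes time $2^{o(n)}$, while $\dim H \ge 12^n$.
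\end{proof}

\begin{remark}
The R\'enyi entropies are non-increasing in their order, and the states \eqref{flat} have flat spectrum. The formula for $H_{\min}(\mc N^{\otimes m})$ with $m$ even therefore holds for all R\'enyi orders in $[0,2]$.
\end{remark}

\begin{remark}
The gain in Theorem \ref{RD} is only a power of $\log n$, so our proof requires $k$ to be very large. It says nothing about small examples. In particular, we do not know whether the lower bound $\frac12 \log 5$ of \cite{CLW26b} is the capacity of the five-qubit channel constructed there.
\end{remark}

\subsection{The entanglement cost}

The {\it entanglement of formation} $E_F(\rho)$ of a bipartite state is the least average entanglement entropy of a decomposition of $\rho$ into pure states. It is convex, and subadditive under tensor products. The {\it entanglement cost} $E_C(\rho)$ is the asymptotic number of Bell pairs per copy needed to prepare $\rho$ by local operations and classical communication. By \cite{HHT01}, $E_C(\rho) = \lim_{m} E_F(\rho^{\otimes m})/m$.

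\begin{theorem} \label{cost}
Let $V$ be as in Theorem \ref{main}, and let $\rho$ be the maximally mixed state on the subspace $\alpha_V(H) \subset \C^d \otimes H$. Then
\[
E_F(\rho) = \log d - o(1), \qquad E_C(\rho) = \log d - \frac L2 .
\]
\end{theorem}

\begin{proof}
Every vector in a decomposition of $\rho^{\otimes m}$ belongs to $\alpha_V(H)^{\otimes m}$, so
\[
H_{\min}(\mc N^{\otimes m}) \le E_F(\rho^{\otimes m}) \le m \log d .
\]
Theorem \ref{main} now gives the estimate for $E_F$ and the lower bound for $E_C$.

Let $\mu_\sigma$ and $\mu'_\sigma$ be the maximally mixed states on $\alpha_V(H_\sigma)$ and $\alpha_V(H'_\sigma)$. As $B$ runs over the products of a translation and a character of $G$, the vectors $(B \otimes 1)\Omega_\sigma$ form an orthonormal basis of $H_\sigma \otimes H'_\sigma$. By \eqref{regular}, each such $B$ commutes with each $V_x^\sigma$ up to a phase. Hence the output of $(B \otimes 1)\Omega_\sigma$ is conjugate to \eqref{flat} by a diagonal unitary. It follows that
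\[
E_F(\mu_\sigma \otimes \mu'_\sigma) \le 2 \log d - L .
\]
The state $\rho^{\otimes m}$ is the average of a tensor product of $m$ states drawn independently and uniformly from the $\mu_\sigma$ and $\mu'_\sigma$. Match as many factors as possible into pairs $(\mu_\sigma,\mu'_\sigma)$. The expected number of unmatched factors is $O(\sqrt m)$. By convexity and subadditivity,
\[
E_F(\rho^{\otimes m}) \le m\Big(\log d - \frac L2\Big) + O(\sqrt m),
\]
and we conclude by letting $m \to \infty$.
\end{proof}

\end{document}
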